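\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf 1}
\newcommand{\uin}{u_{\rm in}}
\newcommand{\uout}{u_{\rm out}}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title{Separation in the inviscid limit of the stationary Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that boundary-layer separation changes the inviscid limit of the two-dimensional stationary Navier--Stokes system at leading order. The fluid enters a channel with a no-slip wall as a uniform stream carrying a monotone boundary layer of thickness $\sqrt\nu$. If the velocity and the pressure remain bounded as $\nu\to0$, the limiting stream can follow the wall only where its speed is at least an explicit positive constant. Consequently, at a concave corner or behind a rounded tail, every limit has a separated region of positive area, and the attached potential flow is not attained. No asymptotic expansion is assumed, and reversed flow of any form is allowed inside the channel.

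For an incoming layer of thickness $\nu^\alpha$, $0<\alpha<1/3$, no bound on the solutions is needed. In a channel with equal ends and a wall that is not straight, all solutions stay at a fixed $L^2$ distance from the potential flow.
\end{abstract}

\tableofcontents

\section{Introduction}
The inviscid limit problem asks which Euler flow, if any, describes a viscous flow when the viscosity $\nu$ is small. For a uniform stream passing a solid wall, the obvious candidate is the potential flow that slips along the whole wall. Prandtl \cite{Prandtl} explained why this candidate should often be wrong. The fluid in the boundary layer has lost part of its energy and cannot advance against a large rise in pressure. It leaves the wall, and the outer stream is displaced with it.

For steady flows, the attached case is now understood in many settings. Prandtl's expansion was justified by Guo--Nguyen \cite{GN}, G\'erard-Varet--Maekawa \cite{GM}, Guo--Iyer \cite{GI}, Gao--Zhang \cite{GZ} and Iyer--Masmoudi \cite{IM}. The rigorous theory of separation, on the other hand, concerns mainly the Prandtl system with a prescribed pressure \cite{OS}. Dalibard--Masmoudi \cite{DM} justified the square-root singularity predicted by Goldstein \cite{Goldstein}, and Shen--Wang--Zhang \cite{SWZ} proved that the wall shear vanishes for a broad class of data. Recently, Duong--Ghoul--Iyer--Maekawa \cite{DGIM} proved that the square-root law is stable and constructed the laws $(x^*-x)^{\ell/2}$ for all $\ell\ge1$.

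These results show that an approximation breaks down. They do not decide whether the Navier--Stokes flow leaves the wall. A thin recirculating bubble might carry the stream past the singular point and disappear in the limit, as it does in the formal theory of marginal separation \cite{SSK}. Formal analysis \cite{Stewartson,Sychev} and computation \cite{McLachlan} indicate that this cannot happen under a strong deceleration. The purpose of this paper is to prove it.

Fix $L>0$ and $d\ge1$. Let $\Omega$ be the domain bounded by the inlet, top and outlet
\[
I=\{0\}\times[0,1],\qquad T=[0,L]\times\{1\},\qquad O=\{L\}\times[1-d,1],
\]
and by a simple curve $W$ from $(0,0)$ to $(L,1-d)$. The curve $W$ is horizontal near its endpoints and, apart from them, lies in $(0,L)\times(-\infty,1)$. We consider two configurations.
\begin{itemize}
\item[(a)] \emph{A solid wall.} The curve $W=W_0$ is smooth, except possibly at finitely many corners with straight sides and angle less than $\pi$ on the fluid side. We set $W_1=\emptyset$.
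\item[(b)] \emph{A rounded tail.} The curve $W$ consists of a solid arc $W_0$ followed by a horizontal segment $W_1$, an axis of symmetry. The arc $W_0$ meets $W_1$ at a right angle and forms a smooth curve with its mirror image.
\end{itemize}
We study the system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \dv u=0&&\text{in }\Omega,\\
&u=0&&\text{on }W_0,\\
&u_2=\partial_yu_1=0&&\text{on }T\cup W_1,\\
&u_1=\uin,\quad\partial_xu_2=0&&\text{on }I,\\
&u_1=\uout,\quad\partial_xu_2=0&&\text{on }O,
\end{aligned}\right.
\end{equation}
with $p(0,1)=0$. An inlet condition of this type is used for attached layers in \cite{GLMZ}.

Let $U\in C^\infty([0,\infty))$ be a nondecreasing profile with $U(0)=0$ and $U'(0)>0$, such that $1-U$ and its derivatives decay exponentially. The Blasius profile is an example. For a layer thickness $\rho$ with $\sqrt\nu\le\rho\le1$, set
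\begin{equation}\label{inflow}
\uin(y)=1-\chi(y/\sqrt\rho)\bigl(1-U(y/\rho)\bigr).
\end{equation}
Here $\chi$ is smooth and nonincreasing, equals one on $[0,1/4]$, and vanishes on $[1/2,\infty)$. In case (a) we take $\uout(y)=d^{-1}\uin((y-1+d)/d)$. In case (b), $\uout$ is the constant with the same flux as $\uin$. Problem \eqref{NS} has a solution for every such $\nu$ and $\rho$ (Proposition~\ref{prop-exist}).

Write $u=(\partial_y\psi,-\partial_x\psi)$, with $\psi=0$ on $W$. The \emph{attached potential flow} $u^E$ has the harmonic stream function $\psi^E$ which equals $0$ on $W$, equals $1$ on $T$, and is affine on $I$ and $O$. We call a solution \emph{$M$-bounded} if $|u|^2+|p|\le M$ in $\Omega$; necessarily $M\ge1$. Every $M$-bounded sequence has a subsequence along which $\psi$ converges uniformly to a Lipschitz function $\bar\psi$, with velocity $\bar u$. The \emph{main stream} $G$ of this limit is the component of $\{\bar\psi>0\}\subset\overline\Omega$ that contains $T$. Its \emph{separated region} is $S=\Omega\setminus G$. For the potential flow, $S$ is empty.

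Define
\begin{equation}\label{constants}
K_0=\sup_{Y>0}U'(Y)\int_0^YU,\qquad \Gamma=2\sqrt M(1+L+d)+1,\qquad C_*=\sqrt{8(5M+K_0)\Gamma},
\end{equation}
and let $q_*$ be the unique root in $(0,1)$ of
\begin{equation}\label{qstar}
\int_0^\infty(1-q^2-U^2)_+\,U\,dY=C_*q.
\end{equation}

\begin{theorem}[Separation of a Prandtl layer]\label{thm-main}
Let $\rho=\sqrt\nu$, and let $\bar\psi$ be the uniform limit of a sequence of $M$-bounded solutions of \eqref{NS} with $\nu\to0$. Then $\bar\psi$ is harmonic in $G\cap\Omega$, and
\begin{equation}\label{speed}
|\bar u|\ge q_*\qquad\text{at every smooth point of }W\setminus\overline S.
\end{equation}
If $\min_W|u^E|<q_*$, then $S$ has positive area. In particular, $\bar u\ne u^E$.
\end{theorem}

\begin{corollary}[Corners, tails and diffusers]\label{cor-main}
Let $\rho=\sqrt\nu$.
\begin{itemize}
\item[\rm(i)] Suppose that $W$ has a corner, as it always does in case {\rm(b)}. For every $U$ and $M$, every limit of $M$-bounded solutions has a separated region of positive area, whose closure contains every corner of $W$. No sequence of solutions $(u,p)$ with $\nu\to0$ converges weakly-$*$ in $L^\infty(\Omega)$ to the potential flow.
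\item[\rm(ii)] Suppose that $W$ is not a straight segment. For every $U$ and $M$ there is $\Lambda_0$ such that, for the profile $U(Y/\Lambda)$ with $\Lambda\ge\Lambda_0$, every limit of $M$-bounded solutions has a separated region of positive area.
\end{itemize}
\end{corollary}

For a thicker layer, whose thickness still tends to zero, the result is unconditional.

\begin{theorem}[Failure of the inviscid limit for all solutions]\label{thm-thick}
Consider case {\rm(a)} with $d=1$, and suppose that $W$ is not a straight segment. Let $\rho=\nu^\alpha$ with $0<\alpha<1/3$. There exist $c,\nu_0>0$ such that every solution of \eqref{NS} with $\nu<\nu_0$ satisfies
\[
\|u-u^E\|_{L^2(\Omega)}\ge c.
\]
Moreover, no sequence of solutions with $\nu\to0$ converges to $u^E$ weakly in $L^2(\Omega)$.
\end{theorem}

\paragraph{Relation to the classical theory of separation.}
On the upstream side of a corner of angle $2\pi/3$, the quantity $|u^E|^2$ vanishes linearly. To leading order this is the constant adverse pressure gradient of \cite{DM,DGIM}. Corollary~\ref{cor-main} shows that this outer flow cannot be maintained up to the corner by any bounded boundary layer, whatever its thickness, its number of scales or its pattern of eddies.

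Equation \eqref{qstar} limits the pressure rise in terms of the incoming energy deficit, in the spirit of Stratford's approximate criterion \cite{Stratford}. A different restriction on steady inviscid limits is the Prandtl--Batchelor principle \cite{Batchelor}, proved for smooth limits by Gui--Xie--Xu \cite{GXX}. That principle is an interior condition, and every potential flow satisfies it. The restriction \eqref{speed} is a condition at the wall. We are not aware of an earlier theorem that excludes the attached flow as a limit of stationary solutions.

\paragraph{Novelties.}
The proof works with the Bernoulli function $H=p+|u|^2/2$. Its maximum principle was used by Gilbarg--Weinberger \cite{GW}. The two-sided maximum principle for $H-\psi\Delta\psi$, and the monotonicity of this function along level curves of the vorticity, come from Amick \cite{Amick}. Integration over regions bounded by level curves of $H$ is central to the work of Korobkov--Pileckas--Russo \cite{KPR}. The role of the circulation as an effective diffusivity across streamlines is classical \cite{Batchelor,RY}.

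We add three ingredients. First, the vorticity is nonnegative on every component of a superlevel set of $H$ that avoids the wall. Second, this sign bounds the circulation along the level curves. It thereby bounds the diffusion of energy into the layer, although the shape of the streamlines is unknown. Third, we balance the energy at the highest level of $H$ that connects the stream to the wall. At that level, planar topology reduces the contribution of the wall to two point values of the vorticity.

\begin{remark}[Comment on the hypotheses]
Boundedness is an assumption in Theorem~\ref{thm-main}; we do not prove that bounded sequences exist. Thus, for $\rho=\sqrt\nu$, we do not exclude convergence to $u^E$ accompanied by blow-up of $\|u\|_\infty+\|p\|_\infty$. The constant $C_*$ is not sharp, and we do not identify the point of detachment. The proofs use the energy deficit of the incoming layer and the fact that no fluid enters through $O$. They do not cover an isolated body in an unbounded stream.
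\end{remark}

\subsection*{Notation}
\paragraph{General conventions.}
We write $\nabla^\perp=(\partial_y,-\partial_x)$ and $\omega=\Delta\psi=\partial_yu_1-\partial_xu_2$. With this sign, an attached layer has positive vorticity. The outer normal is $n$, and $\partial_s$ is the counterclockwise tangential derivative, so that $\nabla^\perp g\cdot n=\partial_sg$. Smooth points of $W$ exclude its endpoints. Constants $C$ are independent of $\nu$ and may depend on all parameters fixed before $\nu\to0$. We pass to subsequences without relabeling. Set $I_1=\{0\}\times[1/2,1]$, where $\uin=1$.

\paragraph{Boundary values.}
On $W$ we have $\psi=0$ and $\omega\,\partial_n\psi=0$. On $I\cup T\cup O$, as $\rho\to0$,
\begin{equation}\label{bdry}
\omega\ge0,\qquad \omega\psi\le K_0+o(1),\qquad \int\omega\,ds\le2,\qquad\int|\partial_s\omega|\,ds\le C/\rho.
\end{equation}
The drop in the flux of a function $f$ between inlet and outlet is
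\begin{equation}\label{drop}
\cD[f]:=-\int_{\partial\Omega}f\,u\cdot n\,ds=\int_If\uin\,dy-\int_Of\uout\,dy.
\end{equation}

\paragraph{Level sets.}
Superlevel sets and their components are taken in $\overline\Omega$. A value of $g\in\{H,\psi,\omega\}$ is \emph{regular} if it is regular for $g|_\Omega$ and $g|_{\partial\Omega}$ and is not attained at a corner. Almost every value is regular. Its level set consists of finitely many closed curves and arcs ending on $\partial\Omega$. If $A$ is a union of components of $\{g>t\}$ and $b$ is Lipschitz with $b(t)=0$, then $b(g)\one_A$ is a continuous Sobolev function with gradient $b'(g)\one_A\nabla g$.

For $0<c<1/2$, let $G_c$ be the component of $\{\psi>c\}$ that contains $T$. The value $c$ is taken at exactly two boundary points, one on $I$ and one on $O$. If $c$ is regular, they are joined by a streamline $\Sigma_c$, which separates $T$ from $W$.

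\section{Formal derivation of the separation criterion}
\subsection{The Bernoulli function}
The momentum equation is equivalent to either of the exact identities
\begin{equation}\label{gradH}
\nabla H=\omega\nabla\psi+\nu\nabla^\perp\omega,\qquad \nabla^\perp H=\omega u-\nu\nabla\omega.
\end{equation}
They imply
\begin{equation}\label{eqs}
u\cdot\nabla\omega=\nu\Delta\omega,\qquad u\cdot\nabla H=\nu\nabla\psi\cdot\nabla\omega,\qquad \nu\Delta H-u\cdot\nabla H=\nu\omega^2.
\end{equation}
Thus $\omega$ satisfies the two-sided maximum principle, and $H$ is a subsolution. The second equation in \eqref{eqs} and the coarea formula give
\begin{equation}\label{oscH}
\int_c^{1/2}\osc_{\Sigma_t}H\,dt\le\nu\|u\|_{L^2}\|\nabla\omega\|_{L^2(G_c)}.
\end{equation}

\subsection{The energy balance}
This subsection is heuristic. Suppose that a thin layer reaches a point where the outer speed is $q<1$. The pressure there is $h=(1-q^2)/2$, so every particle that passes needs $H\ge h$. At the inlet $H\approx\uin^2/2$. The slow particles must therefore receive energy at the rate
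\begin{equation}\label{demand}
\sqrt\nu\int_0^\infty(h-U^2/2)_+\,U\,dY.
\end{equation}
The fast particles have a surplus of at most $q^2/2$. Those with $\psi<\lambda\sqrt\nu$ can supply at most $\lambda\sqrt\nu\,q^2/2$. The others supply energy by diffusion, at a rate of order $\nu\int\omega|u|\,ds$ along a level curve of $H$. If $\omega\psi$ and the circulation $\int|u|\,ds$ are bounded, this rate is $O(\sqrt\nu/\lambda)$. Optimizing in $\lambda$ bounds \eqref{demand} by $Cq\sqrt\nu$, which leads to \eqref{qstar}.

Two steps have no evident justification for a Navier--Stokes flow. The pressure need not be constant across a layer that contains eddies. Also, the streamlines might fold many times, so that the circulation and the diffusion become arbitrarily large.

\section{Strategy of the proof}
\subsection{Estimates common to both regimes}
The following propositions are proved in Sections~\ref{sec-exist}, \ref{sec-transport} and~\ref{sec-sign}, respectively.

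\begin{proposition}[Existence and rough bounds]\label{prop-exist}
For $\sqrt\nu\le\rho\le1$, problem \eqref{NS} has a weak solution with $u\in H^1(\Omega)$. Every such solution has $\psi\in W^{3,r}(\Omega)$ for some $r>2$, is smooth on $\overline\Omega$ away from the corners, and satisfies
\begin{equation}\label{rough}
\|\psi\|_{H^2}\le C\nu^{-1}(1+\|u\|_{L^2}).
\end{equation}
An $M$-bounded solution also satisfies $\|\omega\|_{L^\infty(W)}\le C/\nu$, with $C$ depending on $M$.
\end{proposition}

In particular, $u$, $\omega$ and $H$ belong to $W^{1,r}(\Omega)\subset C(\overline\Omega)$.

\begin{proposition}[Transport in the main stream]\label{prop-transport}
Fix $E>0$ and $0<\alpha<1/3$. Let $\|u\|_{L^2}\le E$ and $\nu^\alpha\le a\le1/8$. Suppose that $\omega=\varpi(\psi)$ on $\partial\Omega\cap\{\psi\ge a\}$, where $|\varpi|+a|\varpi'|\le k\le1/\nu$ on $[a,\infty)$. Then, for small $\nu$,
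\[
\sup_{G_{2a}}|\omega|+a\|\nabla\omega\|_{L^2(G_{2a})}\le C(k+\nu).
\]
\end{proposition}

If $\rho\to0$ and $c\in(0,1/4)$ is fixed, we may take $a=c/2$ and $\varpi=0$. With \eqref{gradH}, this gives
\begin{equation}\label{outer}
\sup_{G_c}|\omega|+\|\nabla H\|_{L^2(G_c)}\le C\nu.
\end{equation}

The next proposition replaces the assumption that the pressure is constant across the layer.

\begin{proposition}[Bernoulli's inequality at the wall]\label{prop-wall}
Consider solutions with $\nu,\rho\to0$ and $u\rightharpoonup\bar u=\nabla^\perp\bar\psi$ in $L^2$, where $\bar\psi\in C(\overline\Omega)$ has main stream $G$. Fix $h_1<h_2$. Suppose that, after a constant depending on $\nu$ is added to $H$,
\begin{equation}\label{gap-hyp}
H\ge h_2\text{ on }I_1,\quad\text{and the component $A$ of $\{H>h_1\}$ containing $I_1$ avoids }W.
\end{equation}
Let $D$ be a disc centered at a smooth point $z\in W$, such that $D\cap\Omega\subset G$ and $\bar\psi$ is harmonic in $D\cap\Omega$. Then $|\bar u(z)|^2\ge2(h_2-h_1)$.
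\end{proposition}

\subsection{The two regimes}
Both theorems are obtained by verifying \eqref{gap-hyp}. When $\rho\gg\nu^{1/3}$, Proposition~\ref{prop-transport} and \eqref{oscH} show that $H$ is almost constant along a streamline deep inside the layer. This streamline screens the wall from the fluid with large $H$.

When $\rho=\sqrt\nu$, the function $H$ changes by order one along the streamlines of the layer. We then make the balance of Section~2.2 rigorous. The argument takes place in the region of large $H$, where the vorticity has a sign.

\section{Separation in the Prandtl regime}
\subsection{The a priori estimate}
The following estimate is proved in Section~\ref{sec-gap}.

\begin{proposition}[The Bernoulli gap]\label{prop-gap}
Consider $M$-bounded solutions with $\rho=\sqrt\nu\to0$. Then $H\to1/2$ uniformly on $I_1$. Let $0<q<q_*$ and $h=(1-q^2)/2$. For small $\nu$, no component of $\{H>h\}$ meets both $I_1$ and $W$.
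\end{proposition}

\subsection{Proof of Theorem~\ref{thm-main}}
\emph{The speed at the wall.}
By uniform convergence, each compact subset of $G$ lies in $G_c$ for some $c>0$ and all small $\nu$. Hence \eqref{outer} shows that $\bar\psi$ is harmonic in $G\cap\Omega$. It also shows that $u\to\bar u$ locally uniformly there, and that the bounded functions $H$ converge almost everywhere in $G$ to a constant.

By Proposition~\ref{prop-gap}, condition \eqref{gap-hyp} holds whenever $(1-q_*^2)/2<h_1<h_2<1/2$. Proposition~\ref{prop-wall} gives \eqref{speed}.

\medskip\noindent\emph{The area of the separated region.}
Assume $\min_W|u^E|<q_*$. If $S$ were empty, then $\bar\psi=\psi^E$, contrary to \eqref{speed}. Suppose that $S$ is nonempty and has zero area. Then $G$ is dense, $\bar\psi\ge0$, and $S=\Omega\cap\{\bar\psi=0\}$. Bounded convergence in the momentum equation gives
\[
\dv\bigl(\bar u\otimes\bar u-\tfrac12|\bar u|^2\,\mathrm{Id}\bigr)=0\quad\text{in }\Omega.
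\]
These are the Cauchy--Riemann equations for $\Phi=(\bar u_1-i\bar u_2)^2$. Thus $\Phi$ is holomorphic in $\Omega$, and it is not identically zero.

Let $z_0\in S$, and let $m\ge0$ be the order of vanishing of $\Phi$ at $z_0$. Choose a conformal coordinate $\xi$ centered at $z_0$ such that $\Phi\,dz^2=(d\xi^{(m+2)/2})^2$, and put $\theta=|\operatorname{Im}\xi^{(m+2)/2}|$. Then $\nabla\bar\psi=\pm\nabla\theta$ almost everywhere. In each of the $m+2$ sectors of $\{\theta>0\}$, it follows that $\bar\psi=F(\theta)$, with $F\ge0$, $F(0)=0$ and $|F'|=1$ almost everywhere. By harmonicity, $F$ is affine on every interval where it is positive. Therefore $F(\theta)=\theta$, and near $z_0$ the set $S$ consists of $m+2\ge2$ arcs issuing from $z_0$.

Hence $S$ is a relatively closed, locally finite graph without endpoints. Following it without turning back, we find either a Jordan curve or a simple curve that leaves every compact subset of $\Omega$ in both directions. Either curve disconnects the simply connected domain $\Omega$. This is impossible, because $G\cap\Omega$ is connected and dense. \qed

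\subsection{Proof of Corollary~\ref{cor-main}}
If a harmonic function is continuous up to a corner of angle less than $\pi$ and vanishes on both sides, its gradient tends to zero at the vertex. Applying this to $\psi^E$ gives $\min_W|u^E|=0$. Applying it to $\bar\psi$ and using \eqref{speed} shows that each corner lies in $\overline S$. Weakly-$*$ convergent sequences are bounded, so (i) follows.

For (ii), we first observe that
\begin{equation}\label{decel}
\min_W|u^E|<1\qquad\text{unless $W$ is a straight segment.}
\end{equation}
Indeed, let $y_0=\min_Wy\le0$. The maximum principle gives $0\le\psi^E\le(y-y_0)/(1-y_0)$. If $y_0<0$, then $|u^E|\le1/(1-y_0)<1$ at a lowest point of $W$. If $y_0=0$, then $y-\psi^E$ is nonnegative and not identically zero, and Hopf's lemma applies on the flat part of $W$.

Replacing $U(Y)$ by $U(Y/\Lambda)$ leaves $K_0$ unchanged and multiplies the left side of \eqref{qstar} by $\Lambda$. Thus $q_*\to1$ as $\Lambda\to\infty$, and Theorem~\ref{thm-main} applies. \qed

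\section{Separation of thicker layers and proof of Theorem~\ref{thm-thick}}
It suffices to exclude a sequence with $\nu\to0$ and $u\rightharpoonup u^E$ in $L^2$. Fix a small $\epsilon>0$ and set $a=\epsilon\rho$.

Since $d=1$, the data on $I$ and $O$ coincide. Hence $\omega=\varpi(\psi)$ on $I\cup T\cup O$, where $\varpi(\int_0^y\uin)=\uin'(y)$ and $\varpi$ is extended by zero to the right. On $[a,\infty)$ we have $|\varpi^{(j)}|\le C\rho^{-1-j}$ for $j\le2$. Proposition~\ref{prop-transport}, with an exponent between $\alpha$ and $1/3$, gives
\begin{equation}\label{thick-bounds}
\sup_{G_{2a}}|\omega|\le C\rho^{-1},\qquad\|\nabla\omega\|_{L^2(G_{2a})}\le C\rho^{-2}.
\end{equation}

\medskip\noindent\emph{A streamline on which $H$ is almost constant.}
By \eqref{oscH}, there is a regular $c\in(3a,4a)$ with $\osc_{\Sigma_c}H\le C\nu\rho^{-3}\to0$. Let $(0,y_c)$ be the endpoint of $\Sigma_c$ on $I$, and normalize $H(0,y_c)=0$. Then $H=o(1)$ on $\Sigma_c$. Moreover,
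\[
\uin(y_c)^2\le2c\|\uin'\|_\infty\le C_0\epsilon,
\]
with $C_0$ independent of $\epsilon$.

\medskip\noindent\emph{The Bernoulli function at the inlet.}
Put $w=\omega-\varpi(\psi)$ and $\eta=\zeta(\psi/a)\one_{G_{2a}}$. Here $\zeta\ge0$ is smooth, vanishes on $(-\infty,2]$, and equals one on $[3,\infty)$. Test the vorticity equation with $\eta\min(1,w_+/t)\in H_0^1$, where $t>0$. The transport term vanishes, since $u\cdot\nabla\omega=u\cdot\nabla w$ and $u\cdot\nabla\eta=0$. Integration by parts and \eqref{thick-bounds} give
\[
\frac1t\int_{\{0<w<t\}}\eta|\nabla w|^2\le\int w_+|\Delta\eta|+\int\eta\,|\Delta(\varpi(\psi))|\le C\rho^{-3}\bigl(1+\|u\|_{L^2}^2\bigr).
\]
As $t\downarrow0$, the lower limit of the left side is at least $\int_I\eta\,(\partial_x\omega)_+\,dy$. On $I$, equation \eqref{gradH} reads
\begin{equation}\label{Hy}
\partial_yH=\tfrac12(\uin^2)'-\nu\partial_x\omega.
\end{equation}
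Consequently $H\ge\frac12(1-C_0\epsilon)-C\nu\rho^{-3}$ on $I_1$.

\medskip\noindent\emph{Conclusion.}
Since $\Sigma_c$ separates $I_1$ from $W$, condition \eqref{gap-hyp} holds for small $\nu$ with $h_1=\epsilon$ and $h_2=\frac12-C_0\epsilon$. Proposition~\ref{prop-wall} gives $|u^E|^2\ge1-2(C_0+1)\epsilon$ at every smooth point of $W$. Letting $\epsilon\to0$ contradicts \eqref{decel}. \qed

\section{Vorticity on superlevel sets of the Bernoulli function}\label{sec-sign}
\subsection{The sign of the vorticity}

\begin{lemma}[Positivity]\label{lem-sign}
If a component $A$ of $\{H>h\}$ does not meet $W$, then $\omega\ge0$ in $A$.
\end{lemma}
\begin{proof}
Let $z\in A$. Choose a regular value $t\in(h,H(z))$, and let $A_t$ be the component of $\{H>t\}$ that contains $z$. Its relative boundary consists of closed curves and of arcs ending on $\partial\Omega\setminus W$.

Orient such an arc by $\tau=\nabla^\perp H/|\nabla H|$. By \eqref{gradH},
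\[
0<|\nabla H|=\omega\,u\cdot\tau-\nu\partial_\tau\omega.
\]
Hence $\partial_\tau\omega<0$ at every zero of $\omega$ on the arc, endpoints included. Once $\omega$ is negative, it therefore stays negative up to the terminal point. There $\omega\ge0$ by \eqref{bdry}. Thus $\omega\ge0$ on the whole arc.

None of the closed curves encloses $A_t$, since $H$ is a subsolution. Add to $A_t$ the discs that they bound. The boundary of the resulting set lies in the arcs and in $\partial\Omega\setminus W$, where $\omega\ge0$. The maximum principle gives $\omega(z)\ge0$.
\end{proof}

Along a level curve of $H$, the ratio $|\nabla H|/\omega$ is approximately the speed. The next inequality compares its integral with a circulation.

\begin{lemma}[Circulation inequality]\label{lem-circ}
Let $A$ be a union of components of $\{H>h\}$ that avoid $W$. Let $b$ be Lipschitz and nondecreasing, with $b(h)=0$ and $0\le b\le1$. For $0<\delta<1$ and $\kappa>0$, set $B=b(H)\one_A$ and $\ell=\log(1+\omega_+/\kappa)$. Then, almost everywhere,
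\begin{equation}\label{circ}
(1-\delta)\frac{\nabla B\cdot\nabla H}{\omega+\kappa}+B\omega
\le\dv(B\nabla\psi)+\nu\nabla^\perp\ell\cdot\nabla B+\frac{\kappa\|b'\|_\infty}{4\delta}|u|^2.
\end{equation}
Both terms on the left are nonnegative; they are understood to vanish outside $A$.
\end{lemma}
\begin{proof}
On $A$ we have $\omega\ge0$. Multiply the first identity in \eqref{gradH} by $\nabla H/(\omega+\kappa)$ to obtain
\[
\frac{|\nabla H|^2}{\omega+\kappa}=\nabla\psi\cdot\nabla H+\nu\nabla^\perp\ell\cdot\nabla H-\frac{\kappa\,\nabla\psi\cdot\nabla H}{\omega+\kappa}.
\]
The last term is at most $\delta|\nabla H|^2/(\omega+\kappa)+\kappa|u|^2/(4\delta)$ in absolute value. Multiply by $b'(H)\one_A$ and add $B\omega=B\Delta\psi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-wall}}
\emph{The set $A$ fills the main stream.}
Let $g=\min\{1,(H-h_1)/(h_2-h_1)\}\one_A$. We claim that $g\to1$ in measure on $G$.

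Fix $c\in(0,1/4)$, and set $\eta=\min(1,\psi-c)\one_{G_c}$ and $v=\eta(1-g)$. By \eqref{outer}, both functions are bounded in $H^1$, and
\[
\eta\nabla v-v\nabla\eta=-\eta^2\nabla g\longrightarrow0\quad\text{in }L^2.
\]
Let $\bar\eta$ and $\bar v$ be their limits, weakly in $H^1$ and almost everywhere. Let $G^c$ be the component of $\{\bar\psi>c\}$ containing $T$. On $G^c$, the quotient $\bar\eta/\min(1,\bar\psi-c)$ is locally $H^1$ and takes only the values $0$ and $1$. It is therefore constant, and its trace on $T$ shows that it equals one. Next, $\bar\eta\nabla\bar v=\bar v\nabla\bar\eta$, so $\bar v/\bar\eta$ is constant on $G^c$. Its trace on $I_1$ is zero. Since the sets $G^c$ exhaust $G$, the claim follows.

\medskip\noindent\emph{Localization of \eqref{circ}.}
Shrink $D$ so that it meets $\partial\Omega$ only in a smooth arc of $W$, and let $\varphi\in C_c^\infty(D)$. Fix $b$ as in Lemma~\ref{lem-circ}, with $b(h_1)=0$ and $b(h_2)=1$. Fix $\delta<1/2$ and $\kappa=\delta^2$. Since $B=0$ on $W$, integration by parts and Young's inequality give
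\[
\nu\int\varphi^2\nabla^\perp\ell\cdot\nabla B
=\nu\int\ell\,\nabla\varphi^2\cdot\nabla^\perp B
\le\delta\int\varphi^2\frac{\nabla B\cdot\nabla H}{\omega+\kappa}+C\nu^2\int\ell^2(|\omega|+1).
\]
The last term is $O(\sqrt\nu)$, by $\ell^2\le C|\omega|^{1/2}$ and \eqref{rough}.

Put $\beta(t)=\int_{h_1}^t\sqrt{bb'}$. The arithmetic--geometric mean inequality gives
\[
(1-2\delta)\frac{\nabla B\cdot\nabla H}{\omega+\kappa}+B(\omega+\kappa)\ge2\sqrt{1-2\delta}\,\bigl|\nabla(\beta(H)\one_A)\bigr|.
\]
Integrating \eqref{circ} against $\varphi^2$, we obtain
\begin{equation}\label{local}
2\sqrt{1-2\delta}\int\varphi^2\bigl|\nabla(\beta(H)\one_A)\bigr|\le-\int B\nabla\psi\cdot\nabla\varphi^2+C_1\delta+o(1),
\end{equation}
where $C_1$ is independent of $\delta$.

\medskip\noindent\emph{Passage to the limit.}
By the claim, $B\to1$ and $\beta(H)\one_A\to\beta(h_2)$ in $L^2(D\cap\Omega)$. Since $\bar\psi$ is positive and harmonic there, the first term on the right of \eqref{local} tends to
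\[
-\int\nabla\bar\psi\cdot\nabla\varphi^2=\int_W\varphi^2|\bar u|\,ds.
\]
The function $\beta(H)\one_A$ vanishes on $W$. Extend it by zero to $D$, and use the lower semicontinuity of the total variation. Letting $\nu\to0$ and then $\delta\to0$ gives
\[
2\beta(h_2)\int_W\varphi^2\,ds\le\int_W\varphi^2|\bar u|\,ds.
\]
Thus $|\bar u(z)|\ge2\beta(h_2)$. Finally, take $b=\min(\theta/\epsilon,\sqrt\theta)$ on $[h_1,h_2]$, with $\theta=(t-h_1)/(h_2-h_1)$. Then $\beta(h_2)\to\sqrt{(h_2-h_1)/2}$ as $\epsilon\to0$. \qed

\section{Derivation of the a priori estimate in the Prandtl regime}\label{sec-gap}
We prove Proposition~\ref{prop-gap}. Throughout, the solutions are $M$-bounded and $\rho=\sqrt\nu$, so that $|H|\le M$. Fix a small $\delta>0$ and set
\[
\sigma=\delta\sqrt\nu,\qquad I'=\{0\}\times[\sigma,1],\qquad W'=W\cup(\{0\}\times[0,\sigma]).
\]
Constants $C$ may depend on $\delta$.

\subsection{Pointwise estimates}
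\begin{lemma}[Vorticity and inlet bounds]\label{lem-point}
For small $\nu$,
\begin{align}
|\omega\psi|&\le2M+K_0+o(1)&&\text{in }\Omega,\label{amick}\\
\bigl|H(0,y)-\tfrac12\uin(y)^2\bigr|&\le C\nu/y&&\text{for }\sigma\le y\le1.\label{inlet}
\end{align}
\end{lemma}
\begin{proof}
Consider Amick's function $\gamma=H-\omega\psi$. By \eqref{gradH} and \eqref{eqs},
\[
\nabla\gamma=-\psi\nabla\omega+\nu\nabla^\perp\omega,\qquad\Delta\gamma=-(\nabla\psi+\nu^{-1}\psi u)\cdot\nabla\omega.
\]
Since $|\nabla\gamma|\ge\nu|\nabla\omega|$, the quantity $|\Delta\gamma|$ is bounded by a multiple of $|\nabla\gamma|$. Thus $\gamma$ attains its extrema on $\partial\Omega$, where $|\gamma|\le M+K_0+o(1)$. This proves \eqref{amick}.

Fix $y_1\in[\sigma,1]$, and let $D_r$ be the part of $\Omega$ within distance $ry_1$ of $(0,y_1)$. For $y\ge\sigma/2$ we have $\uin\ge c$, $\psi(0,y)\ge cy$ and $|\uin^{(j)}|\le Cy^{-j}$ for $j\le3$, with $c=c(\delta)>0$. Since $|\nabla\psi|\le\sqrt M$, there is $r>0$, independent of $y_1$ and $\nu$, such that $\psi\ge cy_1/2$ in $D_r$. By \eqref{amick}, $|\omega|\le C/y_1$ there.

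The function $\psi(x,y)-\psi(0,y)$ vanishes on $I\cup T$. In $D_r$ its gradient is bounded and its Laplacian is $O(1/y_1)$. Odd reflection and the interior $C^{1,1/2}$ estimate at scale $y_1$ give $|u_1-\uin|\le C(x/y_1)^{1/2}$ in $D_{r/2}$. After decreasing $r$, we have $u_1\ge c/2$ in $D_r$.

The function $w=\omega-\uin'(y)$ also vanishes on $I\cup T$. In $D_r$ it satisfies
\[
|w|\le C/y_1,\qquad|\nu\Delta w-u\cdot\nabla w|\le C/y_1^2.
\]
Use the barrier $Z=C_1y_1^{-3}(x^2+(y-y_1)^2)+C_2y_1^{-2}x$. For $C_1$ large, $Z\ge|w|$ on $\partial D_r$. Since $\nu\le y_1$,
\[
\nu\Delta Z-u\cdot\nabla Z\le(CC_1-cC_2/2)\,y_1^{-2}.
\]
For $C_2$ large, comparison gives $|w|\le Z$. Hence $|\partial_x\omega(0,y_1)|\le C_2/y_1^2$. Integrating \eqref{Hy} from $y=1$, where $H=1/2$, proves \eqref{inlet}.
\end{proof}

Estimate \eqref{inlet} contains the first assertion of Proposition~\ref{prop-gap}. Suppose that the second assertion fails along a sequence. Define the critical level
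\[
h_*=\sup\{t:\text{ some component of $\{H>t\}$ meets both $I'$ and $W'$}\}.
\]
Then $h\le h_*\le M$. Choose a regular value $t\in(h_*-\sigma,h_*)$, and a component $A_t$ of $\{H>t\}$ that meets $I'$ and $W'$.

Let $A$ be the union, possibly empty, of the components of $\{H>h_*\}$ that lie in $A_t$ and meet $I'$. The set $A$ avoids $W'$. Otherwise there would be a path from $I'$ to $W'$ on which $\min H>h_*$. Put
\[
b(\theta)=\min\{1,(\theta-h_*)_+/\sigma\},\qquad B=b(H)\one_A,\qquad f=\one_A\int_{h_*}^Hb(\theta)\,d\theta.
\]
On $A$, the function $f$ differs from $H-h_*$ by at most $\sigma$. Thus $\cD[f]$ measures the energy given up by the fast fluid. We estimate it from both sides.

\subsection{The energy required by the layer}
\begin{lemma}[Lower bound]\label{lem-lower}
We have
\[
\liminf_{\nu\to0}\nu^{-1/2}\cD[f]\ge\int_\delta^\infty(h-U^2/2)_+\,U\,dY-5M\delta.
\]
\end{lemma}
\begin{proof}
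\emph{The control region.}
The set $A_t\cap W'$ consists of finitely many intervals. Choose a point $P$ in the interval that is farthest along $W'$ from $I'$, and choose $P'\in A_t\cap I'$. Let $J\subset W'\cup I'$ be the boundary arc between $P$ and $P'$. Define $R$ as the union of $A_t$ and all components of $\overline\Omega\setminus A_t$ that meet $J$.

A path in $A_t$ from $P$ to $P'$ separates these components from $\partial\Omega\setminus J$. Therefore
\[
R\cap\partial\Omega=J\cup(A_t\cap\partial\Omega).
\]
In particular, $R\cap O=A_t\cap O$, and $R\cap W$ is empty or a single interval. The set $\partial R\cap\Omega$ consists of level curves bounding $A_t$. On them $H=t$ and $\partial_nH=-|\nabla H|$, so \eqref{gradH} gives $-\omega\,\partial_n\psi=|\nabla H|+\nu\partial_s\omega$.

\medskip\noindent\emph{The energy identity.}
By \eqref{eqs}, $\dv\bigl((H-t)u-\nu\omega\nabla\psi\bigr)=-\nu\omega^2$. Integrate over $R$ and use $\int_{\partial R}\partial_s\omega\,ds=0$. This yields
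\[
\cD[(H-t)\one_R]=\nu\int_R\omega^2+\nu\int_{\partial R\cap\Omega}|\nabla H|\,ds-\nu\int_{R\cap\partial\Omega}(\omega\,\partial_n\psi+\nu\partial_s\omega)\,ds.
\]
Integrals of $\partial_s\omega$ over arcs are understood as differences of endpoint values. By \eqref{bdry}, the part of the last integral over $I\cup T\cup O$ is bounded. On $W$ we have $\omega\,\partial_n\psi=0$. Since $R\cap W$ is a single interval, its contribution is at most $2\nu\|\omega\|_{L^\infty(W)}\le C$. Hence
\begin{equation}\label{balance}
\cD[(H-t)\one_R]\ge-C\nu.
\end{equation}

\medskip\noindent\emph{The boundary fluxes.}
On $O$ we have $f\le(H-t)\one_R$. On $I'\cap A_t$ we have $H-t\le f+2\sigma$, because the points of this set with $H>h_*$ belong to $A$. On $I\setminus I'$ we have $|H-t|\le3M$, and the flux is at most $\sigma$. With $J'=(J\cap I')\setminus A_t$, estimate \eqref{balance} gives
\[
\cD[f]\ge\int_{J'}(t-H)\uin\,dy-5M\sigma-C\nu.
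\]

If $(0,y)\in J'$, the segment from $(0,y)$ to $P'$ contains a point where $H\le t$. By \eqref{inlet} and the monotonicity of $\uin$, it follows that $H(0,y)\le t+C\nu/y$. The negative part of $t-H$ therefore contributes $O(\nu|\log\nu|)$.

Now fix $Y>\delta$ with $U(Y)^2<2h$. Recall that $t>h-\sigma$. By \eqref{inlet}, for small $\nu$ the point $(0,\sqrt\nu\,Y)$ lies outside $A_t$ and below $P'$, so it belongs to $J'$. Fatou's lemma, applied to the positive part of $t-H$, completes the proof.
\end{proof}

\subsection{The energy supplied by the stream}
\begin{lemma}[Upper bound]\label{lem-upper}
If $\delta$ is small in terms of $M$ and $|\Omega|$, then for every $\lambda>0$,
\[
\limsup_{\nu\to0}\nu^{-1/2}\cD[f]\le\frac{\lambda q^2}2+\frac{(5M+K_0)\Gamma}\lambda.
\]
\end{lemma}
\begin{proof}
\emph{The circulation.}
Integrate \eqref{circ} over $\Omega$, with $\kappa=\delta^3\sqrt\nu$. Since $B=0$ on $W$, the divergence term is at most $\sqrt M(1+L+d)$. The last term is at most $\delta M|\Omega|/4$. The middle term equals $\nu\int_{\partial\Omega}B\,\partial_s\ell\,ds$. Up to an exponentially small contribution of the cutoff in \eqref{inflow}, it is bounded by
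\[
C\int_0^\infty\frac{\nu|U''|}{U'+\delta^3\nu}\,dY.
\]
This tends to zero by dominated convergence, since $U''=0$ wherever $U'=0$. For small $\delta$ and then small $\nu$, we obtain
\begin{equation}\label{global}
\int_\Omega\frac{\nabla B\cdot\nabla H}{\omega+\kappa}+\int_\Omega B(\omega+\kappa)\le\Gamma.
\end{equation}
The same argument applies to the function $\min\{1,(\theta-h_*)_+/(2M)\}$ in place of $b$. It gives $\int_A|\nabla H|^2/(\omega+\kappa)\le2M\Gamma$. By Cauchy--Schwarz and \eqref{global},
\begin{equation}\label{L1}
\int_\Omega B|\nabla H|\le\sqrt{2M}\,\Gamma.
\end{equation}

\medskip\noindent\emph{The outer streamlines.}
Put $\zeta=\min\{1,\psi_+/(\lambda\sqrt\nu)\}$. By \eqref{eqs}, $\dv(\zeta fu)=\nu\zeta B\,\nabla\psi\cdot\nabla\omega$. Multiplying the first identity in \eqref{gradH} by $\nabla(\zeta B)$ and integrating by parts, we find
\[
\cD[\zeta f]=\nu\int_\Omega\bigl(\nabla(\zeta B)\cdot\nabla H+\zeta B\omega^2\bigr)-\nu\int_{\partial\Omega}\zeta B\,(\omega\,\partial_n\psi+\nu\partial_s\omega)\,ds.
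\]
The boundary term is $O(\nu)$ by \eqref{bdry}. For small $\nu$, estimate \eqref{amick} gives
\[
\zeta(\omega+\kappa)\le\frac{2M+K_0+1}{\lambda\sqrt\nu}\quad\text{on }A,\qquad|\nabla\zeta|\le\frac{\sqrt M}{\lambda\sqrt\nu}.
\]
With \eqref{global}, \eqref{L1} and $M\ge1$, it follows that
\[
\cD[\zeta f]\le(5M+K_0)\Gamma\sqrt\nu/\lambda+C\nu.
\]

\medskip\noindent\emph{The inner streamlines.}
We have $f\ge0$ on $O$. On $I$, estimate \eqref{inlet} and $h_*\ge h$ give $f\le q^2/2+o(1)$. Hence $\cD[(1-\zeta)f]\le\lambda\sqrt\nu\,(q^2/2+o(1))$. Adding the two estimates proves the lemma.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{prop-gap}}
Combine Lemmas~\ref{lem-lower} and~\ref{lem-upper}, let $\delta\to0$, and minimize in $\lambda$. By \eqref{constants},
\[
\int_0^\infty(1-q^2-U^2)_+\,U\,dY\le C_*q.
\]
The left side is nonincreasing in $q$, and the right side is strictly increasing. Thus $q\ge q_*$, contrary to our assumption. \qed

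\section{Transport estimates in the main stream}\label{sec-transport}
We prove Proposition~\ref{prop-transport}. Fix an integer $m$ with $m(1-3\alpha)\ge6$, and put $\tau=a/(4m+5)$. For $a\le c\le2a$, set
\[
K(c)=\sup_{G_c}|\omega|,\qquad N(c)=\|\nabla\omega\|_{L^2(G_c)}.
\]

\medskip\noindent\emph{The gradient in terms of the supremum.}
Let $w=\omega-\varpi(\psi)$ on $G_a$, and let $\eta=\min\{1,(\psi-c)/\tau\}^2\one_{G_c}$. Test the vorticity equation with $\eta^2w\in H_0^1$. The transport term vanishes, so $\int\nabla\omega\cdot\nabla(\eta^2w)=0$. Hence
\begin{equation}\label{cacc}
\|\eta\nabla\omega\|_{L^2}\le\|\eta\nabla(\varpi(\psi))\|_{L^2}+2\|w\nabla\eta\|_{L^2}.
\end{equation}
Since $\|u\|_{L^2}\le E$, this gives
\begin{equation}\label{NK}
N(c+\tau)\le C\tau^{-1}(K(c)+k).
\end{equation}

We also need a rough initial bound. Take $c=a$ and $X=\|w\nabla\eta\|_{L^2}$. We have $|\nabla\eta|^2\le4\tau^{-2}\eta|u|^2$. H\"older's and Sobolev's inequalities, \eqref{rough} and \eqref{cacc} give
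\[
X^2\le C\tau^{-2}\|u\|_{L^8}^2\|w\|_{L^2(G_a)}\|\nabla(\eta w)\|_{L^2}\le C\nu^{-4}(\nu^{-2}+X).
\]
Therefore $N(a+\tau)\le C\nu^{-4}$.

\medskip\noindent\emph{The supremum in terms of the gradient.}
By \eqref{oscH}, there are regular values $c_1\in(c,c+\tau)$ and $c_2\in(c+2\tau,c+3\tau)$ such that
\[
V:=\osc_{\Sigma_{c_1}}H+\osc_{\Sigma_{c_2}}H\le C\nu\tau^{-1}N(c).
\]
Let $\mu$ be a regular value of $\omega$ with $k<\mu<\max_{\Sigma_{c_2}}\omega$. Since $|\omega|\le k$ at the endpoints of $\Sigma_{c_2}$, there is $z\in\Sigma_{c_2}$ with $\omega(z)=\mu$.

The level curve of $\omega$ through $z$ is not closed, by the maximum principle. It cannot approach the part of $\partial\Omega$ above $\Sigma_{c_1}$, where $|\omega|\le k$. It therefore reaches $\Sigma_{c_1}$ in both directions. On this curve $\nabla(H-\mu\psi)=\nu\nabla^\perp\omega$ is tangent and nonzero, so $H-\mu\psi$ is monotone along it. Consequently,
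\[
\min_{\Sigma_{c_1}}H\le H(z)-\mu(c_2-c_1)\le\max_{\Sigma_{c_1}}H.
\]
All such numbers $\mu(c_2-c_1)$ thus lie in one interval of length $V$. It follows that $\omega\le k+V/\tau$ on $\Sigma_{c_2}$. The same argument, with $\mu<-k$, bounds $-\omega$. The maximum principle in the region above $\Sigma_{c_2}$ now yields
\begin{equation}\label{KN}
K(c+3\tau)\le k+C\nu\tau^{-2}N(c).
\end{equation}

\medskip\noindent\emph{Iteration.}
The rough bound and \eqref{KN} give $K(a+4\tau)\le C\nu^{-4}$. Combining \eqref{NK} and \eqref{KN} gives
\[
K(c+4\tau)\le k+C\nu^{1-3\alpha}(K(c)+k).
\]
After $m$ steps, $K(2a-\tau)\le2k+\nu$ for small $\nu$. A last application of \eqref{NK} completes the proof. \qed

\section{Existence and regularity of solutions}\label{sec-exist}
We prove Proposition~\ref{prop-exist} by the method of Leray and Hopf; see \cite[Chapter~IX]{Galdi}. Let
\[
\mathcal V=\{\varphi\in H^2\cap H_0^1(\Omega):\partial_n\varphi=0\text{ on }W_0\}.
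\]
All angles of $\Omega$ are less than $\pi$, so $\|\varphi\|_{H^2}\le C\|\Delta\varphi\|_{L^2}$ on $\mathcal V$. Let $\Psi$ be obtained by gluing, with fixed cutoffs in $x$, the primitives of $\uin$ and $\uout$ near the ends to a function of $y$ supported near $T$. It has the prescribed boundary values of $\psi$, its gradient vanishes on $W_0$, and $|\nabla^j\Psi|\le C\rho^{1-j}$ for $j\ge1$. A weak solution is a function $\psi\in\Psi+\mathcal V$ such that
\begin{equation}\label{weak}
\nu\int_\Omega\omega\Delta\varphi+\int_\Omega\omega\,u\cdot\nabla\varphi=\nu\int_I\uin'\,\partial_n\varphi\,dy+\nu\int_O\uout'\,\partial_n\varphi\,dy\qquad(\varphi\in\mathcal V).
\end{equation}
For $\varphi=\psi-\Psi$ we have $u\cdot\nabla\varphi=-u\cdot\nabla\Psi$. The trace inequality and $\rho\ge\sqrt\nu$ then give \eqref{rough}.

\medskip\noindent\emph{Existence.}
Let $\eta_\epsilon$ be Hopf's cutoff. It takes values in $[0,1]$, equals one near zero, vanishes on $[\epsilon,\infty)$, and satisfies $|\eta_\epsilon'(t)|\le\epsilon/t$. Set
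\[
\eta=1-(1-\eta_\epsilon(x))(1-\eta_\epsilon(L-x))(1-\eta_\epsilon(1-y)).
\]
Then $\eta\Psi\in\Psi+\mathcal V$. For $\varphi\in\mathcal V$, the derivative $\partial_y\varphi$ vanishes on $I\cup O$, and $\partial_x\varphi$ vanishes on $T$. Hardy's inequality gives
\[
\|\nabla^\perp(\eta\Psi)\cdot\nabla\varphi\|_{L^2}\le C(\epsilon+\|\eta\|_{L^4})\|\Delta\varphi\|_{L^2}\le\tfrac\nu2\|\Delta\varphi\|_{L^2}
\]
for small $\epsilon$. If $\psi=\eta\Psi+\varphi$, then $u\cdot\nabla\varphi=\nabla^\perp(\eta\Psi)\cdot\nabla\varphi$. Testing \eqref{weak} with $\varphi$ thus gives a coercive estimate in $\mathcal V$. Galerkin's method and the compact embedding $H^2\subset W^{1,4}$ produce a solution. The pressure is recovered from \eqref{gradH}, since $\Omega$ is simply connected.

\medskip\noindent\emph{Regularity.}
We use the following local result; see \cite{ADN} and \cite[Sections~7.2--7.3]{Grisvard}. Let an $H^2$ function vanish with its gradient on a piece of boundary that is smooth or is a straight-sided corner of angle less than $\pi$. There is $r>2$ such that, if its bilaplacian lies in $W^{-1,l}$ with $1<l\le r$, then the function lies locally in $W^{3,l}$, with the corresponding estimate. The same holds in the interior.

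Near $I$, $T$, $O$ and $W_1$, subtract the boundary datum, which is a function of $y$ alone, and reflect oddly across the straight sides. This reduces every boundary point to one of the preceding situations. We have $\nu\Delta^2\psi=\dv(\omega u)$, and initially $\omega u\in L^l$ for all $l<2$. Hence $\psi\in W^{3,l}$ for these $l$. Then $\omega u\in L^r$, and so $\psi\in W^{3,r}$. Elliptic bootstrapping gives smoothness away from the corners.

\medskip\noindent\emph{The wall vorticity.}
Let the solution be $M$-bounded and let $z\in W$. The function $\nu^{-1}\psi(z+\nu\,\cdot)$ solves the problem with unit viscosity, and its gradient is bounded by $\sqrt M$. On unit discs, the rescaled $\Psi$ is bounded in $C^4$, because $\nu\le\rho$. Test the rescaled form of \eqref{weak} with $\zeta^4(\psi-\Psi)$, where $\zeta$ is a cutoff in the unit disc. This bounds the rescaled vorticity locally in $L^2$. The regularity result, applied with $l=2$ and then $l=r$, bounds it locally in $L^\infty$, uniformly in $z$ and $\nu$. Thus $\nu|\omega(z)|\le C$. \qed

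\end{document}
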